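\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\wt}{\widetilde}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\title{The smallest arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We find the smallest nonzero Euler characteristic of an $S$-arithmetic group, as the number field, the simple adjoint group and the set $S$ all vary. It is attained only by the projective orthogonal group of the even unimodular lattice of signature $(18,2)$. Among irreducible cocompact arithmetic lattices in real Lie groups the minimum is $67/8709120000$, attained only by a group built from octonions over $\Q(\sqrt5)$. This gives sharp Hurwitz bounds, independent of the dimension, for irreducible arithmetic locally symmetric manifolds.
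\end{abstract}

\section{Introduction}\label{intro}

Hurwitz's bound $84(g-1)$ reflects the fact that no lattice in $\mathrm{PSL}_2(\R)$ has Euler characteristic closer to zero than the $(2,3,7)$ triangle group. For arithmetic groups there is a bound of this kind that does not depend on the ambient Lie group. Indeed, Borel and Prasad \cite{BP} proved a finiteness theorem for $S$-arithmetic groups of bounded covolume in which the number field, the algebraic group and $S$ all vary (see \cite{BGLS} for absolute rank one). As Belolipetsky \cite{Bel} pointed out, there is therefore an absolutely smallest $S$-arithmetic group. Our aim is to identify it, with size measured by the Euler characteristic.

The groups in question are defined in $\S$\ref{groups}. We allow outer and Galois automorphisms, so they include every irreducible arithmetic lattice in the full isometry group of a symmetric space of noncompact type. In $\S$\ref{bound} we derive from Prasad's formula \cite{Prasad} one lower bound that applies to all of them. It is evaluated in $\S$\ref{large} and $\S$\ref{rational}, and the three cases that survive are settled in $\S$\ref{extremal}.

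\begin{thm}\label{main}
Let $\Gamma$ be an $S$-arithmetic group with $\chi(\Gamma)\neq0$. Then
\[
|\chi(\Gamma)|\ \geq\ c_0=\frac{691\cdot3617\cdot43867}{2^{35}\,3^{14}\,5^3\,7^3\,11^2\cdot13\cdot17\cdot19}=3.06\ldots\times10^{-17}.
\]
Equality holds exactly for $\mathrm O(\II_{18,2})/\{\pm1\}$, where $\II_{18,2}$ is the even unimodular lattice of signature $(18,2)$.
\end{thm}

The corresponding orbifold is the moduli space of elliptic K3 surfaces with a section, divided by complex conjugation. It has cusps. The smallest compact orbifold is quite different. Let $\Gamma_{\mathrm{oct}}$ be the group constructed in $\S$\ref{octonions} from an order of octonions over $\Q(\sqrt5)$ and its triality automorphisms. It acts on the $16$-dimensional symmetric space of $\SO(4,4)$.

\begin{thm}\label{compact}
Let $X$ be a symmetric space of noncompact type and $\Gamma<\Isom(X)$ an irreducible cocompact arithmetic lattice with $\chi(\Gamma)\ne0$. Then
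\[
|\chi(\Gamma)|\ \geq\ c_1=\frac{67}{8709120000}=7.69\ldots\times10^{-9},
\]
with equality exactly for $\Gamma_{\mathrm{oct}}$.
\end{thm}

By the theorems of Margulis, Corlette and Gromov--Schoen, an irreducible lattice is arithmetic unless $X$ is a real or complex hyperbolic space. So the arithmeticity hypothesis in the next statement matters only for those spaces.

\begin{cor}\label{hurwitz}
Let $Y$ be an irreducible arithmetic locally symmetric manifold of noncompact type, of any dimension, with $\chi(Y)\neq0$. Then $|\Isom(Y)|\le|\chi(Y)|/c_0$. If $Y$ is closed, then
\[
|\Isom(Y)|\le\frac{8709120000}{67}\,|\chi(Y)|.
\]
Each bound is attained by infinitely many $Y$.
\end{cor}

Earlier work treats one Lie group, or one series of Lie groups, at a time. Belolipetsky \cite{Bel} showed that among orientable even-dimensional arithmetic hyperbolic orbifolds the least $|\chi|$ is $1.05\ldots\times10^{-15}$, in dimension $16$. Emery and Stover \cite{ES} found the minimum $1.40\ldots\times10^{-10}$ for nonuniform arithmetic lattices in the groups $\mathrm{PU}(n,1)$. See \cite{Dz}, \cite{EK}, \cite{Th} and \cite{DHK} for $\mathrm{PSL}_2(\R)^n$, $\mathrm{Sp}(n,1)$, $\SL_n(\R)$ and $\mathrm{Sp}_{2n}(\R)$. The covolume of $\mathrm O(\II_{18,2})$ is known \cite{GHS}; what is new is its minimality. The scheme of combining the volume formula with a cohomological index bound and a Brauer--Siegel estimate is that of \cite{BP}. To handle all types and fields at once, we cancel the signs of units in the index against the Euler characteristics of the compact duals, and we estimate the narrow class number directly.

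\section{Arithmetic groups}\label{groups}

\subsection{}

Let $k$ be a number field of degree $d$ and absolute discriminant $D$. Let $G$ be an absolutely simple adjoint $k$-group of absolute rank $r$, with Lie algebra $\g$ and exponents $m_1,\dots,m_r$. Let $S$ be a finite set of places containing the archimedean ones, such that $\prod_{v\in S}G(k_v)$ is noncompact. By an \emph{$S$-arithmetic group} we mean a subgroup $\Gamma$ of $\Aut_\Q(\g)$ commensurable with $G(\mc O_S)$. Here $\Aut_\Q(\g)$ is the group of $k$-semilinear automorphisms of $\g$. Uniqueness statements are up to isomorphism of the pair $(\g,\Gamma)$ over $\Q$.

An irreducible arithmetic lattice $\Gamma<\Isom(X)$ is of this form, with $S$ archimedean. To see this, take a normal subgroup of finite index contained in $G(k)$. Its $\Q$-span in the adjoint representation is $\mathrm{End}_k(\g)$, by Zariski density. So $\Gamma$ normalizes this algebra and hence preserves $\g$. The lattice is cocompact if and only if $G$ is anisotropic over $k$. For this, strong approximation, and the Hasse principles for simply connected and adjoint groups, see \cite{PR}.

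\subsection{}\label{classes}

The Euler characteristic $\chi(\Gamma)\in\Q$ is taken in the sense of Wall. It is nonzero if and only if $k$ is totally real and $G(k_v)$ has a compact maximal torus for every real $v$ \cite{Serre}. We assume this from now on.

Let $\ell$ be the splitting field of the quasi-split inner form of $G$, or a cubic subextension of it in type ${}^6D_4$. Put $\Delta=D_\ell/D^{[\ell:k]}$. If $t$ is the number of finite places ramified in $\ell/k$, then $2^t\le\Delta$. At every real place $G$ is an inner form of the compact group, so complex conjugation acts on the Dynkin diagram by the opposition involution. This leaves three classes, and we attach a number $s$ to each.
\begin{itemize}
\item[I.] Types $A_1$, $B_r$, $C_r$, $G_2$, $F_4$, $E_7$, $E_8$. Here $\ell=k$ and $s=0$. The exponents are odd and distinct.
\item[II.] Types $A_r$ with $r\ge2$, $D_r$ with $r\geq5$ odd, and $E_6$. Here $\ell/k$ is a CM extension. The exponents are distinct, at least one is even, and $s=\sum_{m_i\text{ even}}(2m_i+1)$.
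\item[III.] Type $D_r$ with $r\ge4$ even. Here $\ell$ is totally real, $[\ell:k]\le3$ and $s=2r-1$. The exponents are $1,3,\dots,2r-3$ and $r-1$. We call $G$ \emph{inner} if $\ell=k$, and \emph{outer} otherwise.
\end{itemize}

For a real place $v$, let $X_v^u$ be the simply connected compact dual of the symmetric space of $G(k_v)$, and set
\[
\varepsilon_v=\frac{\chi(X_v^u)}{|\pi_0(G(k_v))|},\qquad \varepsilon=\prod_{v\mid\infty}\varepsilon_v .
\]
Then $\varepsilon_v$ is the index, in the full Weyl group, of the real Weyl group of a compact maximal torus. In particular $\varepsilon_v\ge1$. We need its value only in class III. There the noncompact forms are $\so(2r-2b,2b)$ for $1\le b\le r/2$, and $\so^*(2r)$. Their compact duals have Euler characteristics $2\binom rb$ and $2^{r-1}$, and $G(k_v)$ has two components, or four if $b=r/2$. Thus
\begin{equation}\label{eps}
\varepsilon_v=\binom rb\ \ (b<r/2),\qquad \varepsilon_v=\frac12\binom r{r/2}\ \ (b=r/2),\qquad \varepsilon_v=2^{r-2}\ \text{ for }\so^*(2r).
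\end{equation}

\section{A lower bound for the Euler characteristic}\label{bound}

\subsection{}

Put $\Gamma_0=\Gamma\cap G(k)$. Then $[\Gamma:\Gamma_0]\le oa$, where $o\in\{1,2,6\}$ is the number of symmetries of the Dynkin diagram and $a\le d$ is the order of the image of $\Gamma$ in $\Aut(k)$.

Let $\wt G$ be the simply connected cover of $G$, with center $Z$ of order $n$. For $v\notin S$ the group $\Gamma_0$ is bounded in $G(k_v)$, so it normalizes a parahoric subgroup $P_v$ of $\wt G(k_v)$. We may take $P_v=\wt G(\mc O_v)$ for almost all $v$. Let $\Lambda=\wt G(k)\cap\prod P_v$, and let $\Gamma^*\supseteq\Gamma_0$ consist of the elements of $G(k)$ normalizing every $P_v$. Parahoric subgroups of $\wt G(k_v)$ are their own normalizers, so there is an exact sequence
\begin{equation}\label{sequence}
1\longrightarrow Z(k)\longrightarrow\Lambda\longrightarrow\Gamma^*\stackrel{\delta}{\longrightarrow}H^1(k,Z).
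\end{equation}

Let $T$ be the set of finite places that are unramified in $\ell$ and either lie in $S$ or have $P_v$ not hyperspecial. Write $q$ for the residue cardinality at $v$, and
\[
f_m=\frac{m!}{(2\pi)^{m+1}},\qquad g_m=D^{m+1/2}f_m^{\,d}.
\]
The following is Prasad's formula \cite[Theorem 3.7 and Proposition 2.10]{Prasad}, written for the Euler--Poincar\'e measure as in \cite[$\S$4]{BP} and \cite{Gross}.

\begin{thm}\label{formula}
We have
\[
|\chi(\Lambda)|=\Delta^{s/2}\prod_{i=1}^rg_{m_i}\prod_{v\mid\infty}\chi(X^u_v)\prod_{v\nmid\infty}E_v,
\]
where every $E_v>1$. For $v$ unramified in $\ell$, put $E_v^0=\prod_i(1-\eta_iq^{-m_i-1})^{-1}$. Here the $\eta_i$ are the eigenvalues of Frobenius on the basic invariants of the Weyl group; they are roots of unity, equal to $1$ if $\ell=k$.
\begin{enumerate}
\item If $v\in S$, then $E_v=E_v^0\prod_i|1-\eta_iq^{m_i}|$.
\item If $v\notin S$, then $E_v/E_v^0=N^0/N$. Here $N$ is the prime-to-$q$ part of the order of the reductive quotient of $P_v$, and $N^0$ is the same quantity for a hyperspecial subgroup of the quasi-split inner form.
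\item If $v\in T\smallsetminus S$, then $E_v\ge q^{r+1}/(q+1)$.
\end{enumerate}
\end{thm}

Set $\mc E=n^{-|T|}\prod E_v$, and let $t_2$ be the number of primes of $k$ of norm $2$.

\begin{lem}\label{local}
\begin{enumerate}
\item If $r\ge2$, then $E_v\ge n$ for $v\in T$, and so $\mc E\ge1$.
\item If $r=1$, then $\mc E\ge2^{-t_2}\zeta_k(2)$.
\item If $G$ is inner of class III, then $E_v>4E_v^0$ for $v\in T$, and $E_v\ge(2^{2r-3}-1)E_v^0$ for finite $v\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v\in T\cap S$, then $E_v/E_v^0\ge2^m-1$, where $m\ge r$ is the largest exponent. This is at least $n$ when $r\geq2$, and $m=2r-3$ in class III. If $v\in T\smallsetminus S$, then $E_v\ge2^{r+1}/3$, which is at least $n$ except in types $A_1$ and $A_2$. In type $A_2$ the ratio $E_v/E_v^0$ is one of
\[
(q-1)(q^2-1),\quad q^2\pm q+1,\quad (q+1)(q^2\pm q+1)
\]
(see \cite[$\S$2]{PY} and \cite[Theorem 4.1]{St}), and each is at least $3$. In type $A_1$ the ratio is $q\pm1$ for every $v\in T$, which gives (2). Finally, in (3) we have $E^0_v<1.6$, while $2^{r+1}/3>10$.
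\end{proof}

\subsection{}

Write $h^+(F)$ for the narrow class number of a totally real field $F$. In class II, let $w$ be the number of roots of unity in $\ell$ and $\psi$ the quadratic character of $\ell/k$. Define
\[
H=\begin{cases}
h^+(k)&\text{in class I},\\
2^{1-d}\,w\,L(0,\psi)&\text{in class II},\\
h^+(k)^2/4&\text{in class III, inner},\\
2^t\,h^+(\ell)&\text{in class III, outer}.
\end{cases}
\]

\begin{prop}\label{key}
We have $|\delta(\Gamma^*)|\le|Z(k)|\,H\,n^{|T|}\prod_{v\mid\infty}|\pi_0(G(k_v))|$. Consequently
\begin{equation}\label{master}
|\chi(\Gamma)|\ \ge\ \frac{\varepsilon\,\mc E}{o\,a\,H}\,\Delta^{s/2}\prod_{i=1}^rg_{m_i}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{sequence}, $|\chi(\Gamma^*)|=|Z(k)|\,|\chi(\Lambda)|/|\delta(\Gamma^*)|$, so the first assertion implies the second.

At a real place $\wt G(k_v)$ is connected, so $\delta(G(k_v))\cong\pi_0(G(k_v))$. It therefore suffices to show that the subgroup $B$ of classes in $\delta(\Gamma^*)$ that are trivial at all real places has order at most $|Z(k)|Hn^{|T|}$. At a finite place outside $T$ and unramified in $\ell$, the group $\Gamma^*$ lies in the $\mc O_v$-points of a semisimple model of $G$. At such a place the classes in $B$ come from the flat cohomology group $H^1(\mc O_v,Z)$.

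We first treat classes I and III. If $F$ is totally real, the totally positive classes in $F^\times/F^{\times2}$ with even valuation everywhere number at most
\[
[\mc O_F^{\times,+}:\mc O_F^{\times2}]\cdot|\mathrm{Cl}(F)[2]|\le h^+(F).
\]
When $Z=\mu_2$ or $\mu_2^2$, requiring even valuations at $T$ cuts out a subgroup of $B$ of index at most $n^{|T|}$, and the claim follows. When $Z=1$ there is nothing to prove. In the outer case $H^1(k,Z)$ is $\ell^\times/\ell^{\times2}$ if $[\ell:k]=2$, and the kernel of the norm to $k^\times/k^{\times2}$ if $[\ell:k]=3$. The parities of the valuations above $v$ then take at most $4$ values for $v\in T$ and at most $2$ for ramified $v$. Hence $|B|\le4^{|T|}2^th^+(\ell)$.

In class II, $Z$ is the $n$-torsion of the norm one torus $U$ of $\ell/k$, and we have the exact sequence
\[
1\longrightarrow U(k)/U(k)^n\longrightarrow H^1(k,Z)\longrightarrow H^1(k,U).
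\]
By the Hasse norm theorem the last group injects into the sum of the $H^1(k_v,U)$. These have order $2$ at nonsplit places and vanish at split places. Also $H^1(\mc O_v,Z)=U(\mc O_v)/U(\mc O_v)^n$ at unramified places. Impose on $B$ triviality in $H^1(k_v,U)$ at the ramified places and at the inert places of $T$, and valuation divisible by $n$ at the split places of $T$. This gives a subgroup of index at most $2^tn^{|T|}$. Its elements come from $U(k)$ and have divisor divisible by $n$, so there are at most
\[
|\mu(\ell)/\mu(\ell)^n|\cdot h(U)=|Z(k)|\,h(U)
\]
of them, where $h(U)$ is the class number of $U$. The formula of Ono and Shyr (see \cite{GSY}) reads $h(U)=h^-/(2^{t-1}Q)$, with $h^-$ the relative class number and $Q$ the Hasse unit index. Since $h^-=2^{-d}QwL(0,\psi)$, we get $2^th(U)=H$.
\end{proof}

\subsection{}

We need upper bounds for $H$ and lower bounds for $D$.

\begin{lem}\label{narrow}
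A totally real field $F$ of degree $\nu$ satisfies
\[
h^+(F)\le\frac{10.5\,\nu\,D_F\,\zeta_F(2)}{8.21^{\nu}}\le\frac{10.5\,\nu\,D_F}{4.99^{\nu}}.
\]
\end{lem}

\begin{proof}
We may assume $m=\nu-1\geq1$. Let $h$ and $R$ be the class number and regulator, and $R^+$ the regulator of the totally positive units. The Brauer--Siegel inequality at the point $2$ \cite[Ch.~XVI, $\S$1]{Lang} gives
\[
h^+(F)R^+=2^{m}hR\le2\pi^{-\nu}D_F\zeta_F(2).
\]
We bound $R^+$ by the geometry of numbers, as Remak did for $R$. Let $\phi=(1+\sqrt5)/2$. Schinzel \cite{Sch} proved that a totally real algebraic integer other than $0,\pm1$ has logarithmic height at least $\frac12\log\phi$. A totally positive unit $u\ne1$ has a totally real square root, so its height is at least $\log\phi$. Thus the symmetric convex body
\[
\Big\{x\in\R^\nu:\ \sum x_i=0,\ \ \sum\max(x_i,0)<\nu\log\phi\Big\}
\]
contains no nonzero point of the logarithmic lattice of totally positive units. It is a dilate of the root polytope of $A_m$, and its volume in the first $m$ coordinates is $\binom{2m}m(\nu\log\phi)^m/m!$. By Minkowski's theorem this is at most $2^mR^+$. Now $\binom{2m}m\ge4^m/(2\sqrt m)$ and $\nu^m/m!\ge e^m/\sqrt\nu$, so
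\[
R^+\ge\frac{(2e\log\phi)^m}{2\nu}.
\]
The lemma follows from $2e\log\phi=2.616\ldots$ and $\zeta_F(2)\le(\pi^2/6)^\nu$.
\end{proof}

\begin{lem}\label{cm}
In class II, put $C=D\Delta=D_\ell/D$. Then $H\le2wC(\pi/24)^d$. Moreover $w\le6$ if $d=1$, $w\le12$ if $d=2$, and $w\le4d^2$ if $d\ge3$.
\end{lem}

\begin{proof}
The completed $L$-function $\xi(x)=C^{x/2}\big(\pi^{-(x+1)/2}\Gamma(\frac{x+1}2)\big)^dL(x,\psi)$ is entire, and $\xi'/\xi(x)=\sum_\rho\mathrm{Re}\,(x-\rho)^{-1}>0$ for $x>1$. Therefore
\[
L(0,\psi)=\xi(1)\le\xi(2)=C(2\pi)^{-d}L(2,\psi)\le C(\pi/12)^d.
\]
The bounds for $w$ follow from $\varphi(w)\le2d$ and $\varphi(w)\ge\sqrt w$ for $w>6$.
\end{proof}

\begin{lem}\label{disc}
We have $D\ge37.5^d\,4^{t_2}e^{-16}$. If $d\ge3$, then $D\ge49\cdot14^{d-3}$.
\end{lem}

\begin{proof}
The unconditional inequality of Odlyzko and Poitou \cite{Poitou,Odlyzko}, for the positive definite function $u(x)=\max(0,1-|x|/b)$, states that
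\begin{align*}
\log D\ \ge\ {}&d(1+\gamma+\log4\pi)-d\int_0^\infty(1-u(x))\Big(\frac1{\sinh x}+\frac1{2\cosh^2(x/2)}\Big)dx\\
&-4\int_0^\infty u(x)\,dx+4\sum_{\mathfrak p}\sum_{j\ge1}\frac{\log N\mathfrak p}{1+N\mathfrak p^j}\,u(j\log N\mathfrak p).
\end{align*}
Since $1-u(x)\le x/b$, the first integral is at most $(\pi^2/4+2\log2)/b$. So $\log D$ is at least $(4.108-3.854/b)d-2b$ plus the sum over primes. For $b=8$, each prime of norm $2$ contributes more than $1.5>\log4$ through $j=1,2,3$. This proves the first claim. The choice $b=4$ proves the second for $d\ge8$. For $3\le d\le7$ the least totally real discriminants are $49$, $725$, $14641$, $300125$ and $20134393$ \cite{Odlyzko}.
\end{proof}

In class II it is convenient to put $\hat g_m=C^{m+1/2}f_m^{\,d}$. Then $\Delta^{s/2}\prod g_{m_i}$ is the product of $g_m$ over the odd exponents and $\hat g_m$ over the even ones.

\section{Rank one, and fields other than $\Q$}\label{large}

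\begin{prop}\label{notQ}
Suppose that $r=1$, or that $k\ne\Q$ and $G$ is not an inner form of type $D_4$ over $\Q(\sqrt5)$. Then $|\chi(\Gamma)|>9\times10^{-9}>c_1$.
\end{prop}

The proof takes up this section. We apply \eqref{master} with $\varepsilon\ge1$ and $a\le d$, and with $\mc E\ge1$ when $r\ge2$.

\subsection{}

Let $r=1$, with $d$ arbitrary. The factors $\zeta_k(2)$ in Lemmas \ref{local} and \ref{narrow} cancel, and Lemma \ref{disc} absorbs the primes of norm $2$:
\[
|\chi(\Gamma)|\ge\frac{2^{-t_2}D^{1/2}}{10.5\,d^2}\Big(\frac{8.21}{4\pi^2}\Big)^d\ge\frac{e^{-8}\,1.27^d}{10.5\,d^2}>3\times10^{-6}.
\]
The last step uses $1.27^d>d^2/10$ for all $d\ge1$.

\subsection{}

Let $r\ge2$ and $d\ge3$. Since $14^{m+1/2}f_m>1$ for all $m\geq1$, Lemma \ref{disc} shows that each $g_m$ is at least its value at $(d,D)=(3,49)$. Hence
\[
g_1>0.0055,\quad g_2>0.0088,\quad g_3>0.046,\quad g_4>0.59,\quad g_5>14.
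\]
Also $g_{m+1}/g_m=D((m+1)/2\pi)^d>1$ for $m\ge2$. Put $y=D/4.99^d$.

\begin{itemize}
\item \textbf{Class I.} The product of the $g_{m_i}$ is at least $g_1g_3$, so
\[
|\chi(\Gamma)|\ge\frac{g_1g_3}{10.5\,d^2y}.
\]

\item \textbf{Class II.} The least even exponent contributes at least $g_2$. The exponents other than this one and $1$ contribute at least $0.046\cdot0.59>0.027$. By Lemma \ref{cm}, and since $\Delta^{s/2}\geq\Delta$,
\[
|\chi(\Gamma)|\ge\frac{0.027\,g_1g_2}{16\,d^3D\,(\pi/24)^d}.
\]

\item \textbf{Class III.} The product is at least $g_1g_3^2g_5$. Lemma \ref{narrow} and $2^t\le\Delta$ give, for every $d$,
\begin{equation}\label{HIII}
H\le\Delta^2H',\qquad H'=\max\big\{(10.5\,dy)^2/4,\ 21\,dy^2,\ 31.5\,dy^3\big\}.
\end{equation}
As $s\ge7$, we obtain $|\chi(\Gamma)|\ge g_1g_3^2g_5/(6dH')$.
\end{itemize}

All three bounds increase with $D$. After substituting $D=49\cdot14^{d-3}$, each is multiplied by at least $1.8$ when $d$ increases by one. At $d=3$ they exceed $6\times10^{-6}$, $2.7\times10^{-8}$ and $2\times10^{-7}$, respectively.

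\subsection{}

Let $r\ge2$ and $d=2$. For $D=5$,
\[
g_1>0.007173,\quad g_3>0.004142,\quad g_5>0.02657,\quad g_7>0.752,\quad g_9>62,
\]
and $g_m$ increases for $m\ge3$. For general $D$ these values are multiplied by $(D/5)^{m+1/2}$. Any set of distinct odd exponents containing $1$ therefore contributes at least $5.9\times10^{-7}(D/5)^{3/2}$.

\begin{itemize}
\item \textbf{Class I.} Here $H\le0.85D$, so $|\chi(\Gamma)|>6\times10^{-8}$.

\item \textbf{Class II.} Here $oa\le4$ and $H\le0.412\,C$. A quartic field has discriminant at least $117$, so $C\ge12$ always and $C\ge23$ if $D=5$. The $\hat g_m$ increase with $m$.

If $D\ge8$, the odd exponents contribute at least $1.09\times10^{-4}$. We have $\hat g_2/H>0.0065$, $\hat g_4>0.43$ and $\hat g_6>1$. So $|\chi(\Gamma)|>7\times10^{-8}$.

If $D=5$, then $\hat g_2/H>0.017$, $\hat g_4>8$ and $\hat g_4/H>0.84$. In types $A_2$ and $A_3$ we get $|\chi(\Gamma)|\ge0.017g_1g_3/4>10^{-7}$. Every other type has an even exponent at least $4$, and $|\chi(\Gamma)|\ge5.9\times10^{-7}\cdot0.017\cdot8/4>2\times10^{-8}$.

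\item \textbf{Class III.} By \eqref{HIII}, $H\le4.5\,(D/5)^3\Delta^2$. If $r\ge6$, then $g_{r-1}g_9>1$, so the product of the $g_{m_i}$ is at least $5.9\times10^{-7}(D/5)^5$. As $oa\le4$, we get $|\chi(\Gamma)|>3\times10^{-8}$.

If $r=4$, the product is at least $3.26\times10^{-9}(D/5)^{14}$ and $oa\le12$. Thus
\[
|\chi(\Gamma)|>6\times10^{-11}\,(D/5)^{11}\Delta^{3/2}.
\]
This exceeds $10^{-8}$ when $D\ge8$. If $D=5$ and $G$ is outer, then $\ell$ is totally real of degree $4$ or $6$. So $\Delta\ge725/25=29$, and the bound exceeds $9\times10^{-9}$.
\end{itemize}
This proves Proposition \ref{notQ}. \qed

\section{Groups over $\Q$}\label{rational}

\subsection{}

Now $d=D=a=1$ and $g_m=f_m$. We have $f_m<1$ exactly when $m\le16$, and $f_m$ increases for $m\geq6$. So $\Pi_j=f_1f_3\cdots f_{2j-1}$ is smallest at $j=8$. Rounded down, its values are as follows.
\[
\begin{array}{c|ccc}
j&3&4&5\\
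\Pi_j&1.90\times10^{-7}&3.94\times10^{-10}&1.49\times10^{-12}\\ \hline
j&6&7&8\\
\Pi_j&1.57\times10^{-14}&6.55\times10^{-16}&1.45\times10^{-16}\\ \hline
j&9&10&11\\
\Pi_j&2.21\times10^{-16}&2.93\times10^{-15}&4.13\times10^{-13}
\end{array}
\]

\begin{prop}\label{overQ}
If $k=\Q$ and $G$ is not an inner form of type $D_8$ or $D_{10}$, then $|\chi(\Gamma)|>10^{-16}>2c_0$.
\end{prop}

\begin{proof}
By Proposition \ref{notQ} we may assume $r\ge2$.
\begin{itemize}
\item \textbf{Class I.} Here $o=H=1$, so $|\chi(\Gamma)|\ge\Pi_8$.

\item \textbf{Class II.} Lemma \ref{cm} gives $oH\le\pi\Delta$. The resulting bound increases with $\Delta$, so we may evaluate it at $\Delta=3$. Then $oH\le3\pi$ and
\[
\hat g_2>0.1256,\quad\hat g_4>0.3438,\quad\hat g_6>2.351,\quad\hat g_8>30,\quad\hat g_{10}>615,
\]
with $\hat g_m$ increasing. In type $D_r$ the bound is $\Pi_{r-1}\hat g_{r-1}/3\pi>4\times10^{-16}$. In type $E_6$ it is $f_1f_5f_7f_{11}\hat g_4\hat g_8/3\pi>10^{-9}$. In type $A_r$ call it $\beta_r$. Rounded down,
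\[
\begin{array}{c|cccc}
r&2&3&4&5\\
\beta_r&3.3\times10^{-4}&1.3\times10^{-6}&4.4\times10^{-7}&8.7\times10^{-10}\\ \hline
r&6&7&8&9\\
\beta_r&2.0\times10^{-9}&4.2\times10^{-12}&1.2\times10^{-10}&4.8\times10^{-13}
\end{array}
\]
For even $m\ge10$ both $\hat g_m$ and $\hat g_mf_{m+1}$ exceed $1$, so $\beta_r\ge\beta_9$ for $r\ge9$.

\item \textbf{Class III.} The product of the $g_{m_i}$ is $\Pi_{r-1}f_{r-1}$. It exceeds $2.9\times10^{-15}$ unless $r=8$ or $10$, and it always exceeds $8\times10^{-19}$. For inner forms $oH\le3/2$. For outer forms Lemma \ref{narrow} gives $H\le\Delta^2$, and $\Delta\ge5$. So $\Delta^{s/2}/oH\ge5^{r-5/2}/6$, which exceeds $1$ for all $r$ and $1000$ for $r\ge8$. \qedhere
\end{itemize}
\end{proof}

\subsection{}

\begin{prop}\label{anisotropic}
If $k=\Q$, $S=\{\infty\}$ and $G$ is anisotropic over $\Q$, then $|\chi(\Gamma)|>10^{-8}>c_1$.
\end{prop}

\begin{proof}
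We first recall why $G$ has type $A$. The group $G(\R)$ is noncompact and has a compact maximal torus. In every other type, the tables of \cite{Tits66} show that one vertex of the Dynkin diagram is then distinguished over $\R$ and over every $\Q_p$. In Bourbaki's numbering it is vertex $1$ for $B_r$, $G_2$, $E_7$ and $E_8$; vertex $2$ for $C_r$, $D_r$ and $E_6$; and vertex $4$ for $F_4$. Varieties of parabolic subgroups satisfy the Hasse principle \cite{Harder}, so $G$ would be isotropic over $\Q$.

Type $A_1$ is covered by Proposition \ref{notQ}. For $r\ge2$, $\wt G$ is the special unitary group of a Hermitian form over a division algebra with center $\ell$. If this algebra is $\ell$, the form is indefinite in at least three variables and so is isotropic. Otherwise the algebra ramifies above a prime $p$ that splits in $\ell$. Then $\wt G(\Q_p)=\SL_m(\mc D)$, where $\mc D$ is a division algebra of degree $b\ge2$ and $mb=r+1$. By Theorem \ref{formula}(2), $E_p$ is smallest when $P_p$ is maximal, and
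\[
E_p\ \ge\prod_{1\le i\le r,\ b\nmid i}(p^i-1)\ \ge\prod_{1\le i\le r,\ i\text{ odd}}(2^i-1).
\]
The second inequality holds because $b$ divides at most one of two consecutive integers and does not divide $r$. The last product is $217$ for $r=5,6$, it is $27559$ for $r=7,8$, and it exceeds $10^6(r+1)$ for $r\ge9$. Since $\mc E\ge\max\{1,E_p/(r+1)\}$ and $|\chi(\Gamma)|\ge\beta_r\mc E$, the table gives $|\chi(\Gamma)|>1.4\times10^{-8}$ for every $r$.
\end{proof}

\section{The minimal groups}\label{extremal}

\subsection{}

We are left with inner forms of types $D_8$ and $D_{10}$ over $\Q$ and of type $D_4$ over $\Q(\sqrt5)$. Both fields have narrow class number one, so $H=1/4$. By the functional equation,
\[
M:=\prod_ig_{m_i}\prod_vE_v^0=2^{-rd}\prod_i|\zeta_k(-m_i)|.
\]
Thus \eqref{master} becomes
\begin{equation}\label{sharp}
|\chi(\Gamma)|\ge\frac{4\,\varepsilon M}{o\,a}\prod_{v\in T}\frac{E_v}{4E_v^0},
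\end{equation}
and each factor of the product exceeds $1$ by Lemma \ref{local}.

\begin{lem}\label{exact}
In these three cases, suppose that $T=\emptyset$. Then $|\chi(\Gamma^*)|=4\varepsilon M$, and the $G(k)$-conjugacy class of $\Gamma^*$ does not depend on the hyperspecial subgroups $P_v$.
\end{lem}

\begin{proof}
Let $K_v$ be the normalizer of $P_v$ in $G(k_v)$, and $K=\prod K_v$. We have $H^1(k,Z)=(k^\times/k^{\times2})^2$. By Lang's theorem $\delta(K_v)$ consists of all pairs of unit classes. By the Hasse principle for $\wt G$, a class in $H^1(k,Z)$ lifts to $G(k)$ as soon as it lifts at the real places.

The units of $k$ have all signatures. So any element of $\prod_{v\mid\infty}\delta(G(k_v))$ comes from a pair of units, which lifts to some $g\in G(k)$. By strong approximation we can multiply $g$ by an element of $\wt G(k)$ so that it lies in $K$. Hence the bound for $|\delta(\Gamma^*)|$ in Proposition \ref{key} is attained, which gives the first claim.

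Any other coherent family of hyperspecial subgroups is conjugate to $(P_v)$ by some $x\in G(\A_f)$ \cite[$\S$2.5]{Tits79}. Every ideal has a totally positive generator. So there is $g\in G(k)$ such that $\delta(g)$ and $\delta(x)$ have the same valuations modulo $2$. Then $g^{-1}x$ lies in the image of $\wt G(\A_f)$ times $K$, and strong approximation gives $x\in G(k)K$.
\end{proof}

When $T=\emptyset$ the group $G$ is split at every finite place. In the cases below its real forms are split, compact or $\so(18,2)$, and each of these realizes all symmetries of its Dynkin diagram over $\R$. The local classes of $G$ as an inner twist of the split group are then determined. So, by the Hasse principle for adjoint groups, $G$ is determined by its real forms.

\subsection{}

\begin{proof}[Proof of Theorem \ref{main}]
For $k=\Q(\sqrt5)$ we have $\zeta_k(-1)=1/30$, $\zeta_k(-3)=1/60$ and $\zeta_k(-5)=67/630$. So in type $D_4$
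\begin{equation}\label{M4}
M=\frac{67}{17418240000}=\frac{c_1}2,
\end{equation}
and $|\chi(\Gamma)|\ge M/3>10^{-9}$. By Propositions \ref{notQ} and \ref{overQ} we may therefore assume that $k=\Q$ and that $G$ is inner of type $D_8$ or $D_{10}$. The values of $|\zeta(-m)|$ for $m=1,3,\dots,17$ are
\[
\frac1{12},\ \frac1{120},\ \frac1{252},\ \frac1{240},\ \frac1{132},\ \frac{691}{32760},\ \frac1{12},\ \frac{3617}{8160},\ \frac{43867}{14364}.
\]
They give $M=2.48\ldots\times10^{-18}$ for $r=8$, and $M=c_0/20=1.53\ldots\times10^{-18}$ for $r=10$.

If $S$ contains a finite place, then \eqref{sharp} and Lemma \ref{local} give $|\chi(\Gamma)|>4000M>c_0$. Otherwise $G(\R)$ is noncompact. Then $\varepsilon\ge r$ by \eqref{eps}, with equality only for $\so(2r-2,2)$. Thus $|\chi(\Gamma)|\ge2rM$. This is $3.98\ldots\times10^{-17}>c_0$ for $r=8$, and it is $c_0$ for $r=10$.

The lattice $L=\II_{18,2}$ defines a group with $r=\varepsilon=10$ and $T=\emptyset$. It has no similitudes of multiplier $-1$, so $\Gamma^*=\SO(L)/\{\pm1\}$. By Lemma \ref{exact} this group has $|\chi|=40M$. Since $L$ has reflections, $\mathrm O(L)/\{\pm1\}$ has $|\chi|=c_0$.

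Conversely, equality forces $r=\varepsilon=10$, $T=\emptyset$ and $\Gamma_0=\Gamma^*$. These conditions determine $G$, and they determine $\Gamma^*$ up to conjugacy. The normalizer of $\Gamma^*$ is an arithmetic group containing $\Gamma$, so it equals $\Gamma$ by minimality.
\end{proof}

\begin{cor}
If $X$ is Hermitian and $\Gamma$ is an irreducible arithmetic lattice of holomorphic isometries, then $|\chi(\Gamma)|\ge2c_0$. The moduli space of elliptic K3 surfaces with a section attains this bound.
\end{cor}

\begin{proof}
Again only the inner forms of $D_8$ and $D_{10}$ over $\Q$ need attention. There $G(\R)$ has two components, and only the identity component acts holomorphically. Replacing $\Gamma^*$ by its intersection with that component removes the factor $|\pi_0(G(\R))|$ from Proposition \ref{key} and doubles the bound. The holomorphic subgroup of $\mathrm O(L)/\{\pm1\}$ has index two.
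\end{proof}

\subsection{}\label{octonions}

Let $k=\Q(\sqrt5)$. Consider the octonion algebra over $k$ with norm form $\langle1,1,1,1,\phi,\phi,\phi,\phi\rangle$, where $\phi=(1+\sqrt5)/2$. It is definite at one real place and split at all other places. Hence it has an order that is isomorphic to the split octonions over every $\mc O_v$, and this order defines a $G_2$-torsor over $\mc O_k$.

Let $\mc G$ be the twist of the split adjoint group scheme of type $D_4$ by this torsor. The group $\mathfrak S_3$ of triality automorphisms commutes with $G_2$, so it still acts on $\mc G$. Define
\[
\Gamma_{\mathrm{oct}}=\mc G(\mc O_k)\rtimes\mathfrak S_3 .
\]
The real forms of $\mc G$ are $\so(8)$ and $\so(4,4)$, so $\Gamma_{\mathrm{oct}}$ is a cocompact lattice in $\Aut(\so(4,4))$. Here $T=\emptyset$ and $\varepsilon=3$. Lemma \ref{exact} and \eqref{M4} give $|\chi(\Gamma_{\mathrm{oct}})|=12M/6=c_1$.

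\begin{proof}[Proof of Theorem \ref{compact}]
By Propositions \ref{notQ} and \ref{anisotropic} we may assume that $G$ is inner of type $D_4$ over $\Q(\sqrt5)$. By \eqref{eps}, a noncompact real place has $\varepsilon_v=3$ if the form is $\so(4,4)$ and $\varepsilon_v=4$ otherwise.

If both real places are noncompact, then $\varepsilon\ge9$ and $oa\le12$, so \eqref{sharp} gives $|\chi(\Gamma)|\ge3M>c_1$. If only one is, then no automorphism of $\g$ exchanges the two places, so $a=1$ and $|\chi(\Gamma)|\ge2M=c_1$. Equality forces the noncompact form to be $\so(4,4)$, $T=\emptyset$ and $\Gamma_0=\Gamma^*$. This determines $G$ up to Galois conjugation. As before, $\Gamma^*$ is unique up to conjugacy and $\Gamma$ is its normalizer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hurwitz}]
Let $X$ be the universal cover of $Y$. The normalizer $\Gamma$ of $\pi_1(Y)$ in $\Isom(X)$ is an irreducible arithmetic lattice, cocompact if $Y$ is closed, and $|\Isom(Y)|=\chi(Y)/\chi(\Gamma)$. This gives both bounds. Equality holds whenever $\pi_1(Y)$ is a torsion-free normal subgroup of finite index in the corresponding minimal group. There are such subgroups of arbitrarily large index, by Selberg's lemma and residual finiteness.
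\end{proof}

\begin{rem}
Irreducibility is necessary, as powers of the Klein quartic show. Our argument says nothing about nonarithmetic real or complex hyperbolic lattices. It also leaves open which group is smallest when those with $\chi=0$ are admitted and covolume is normalized in some other way.
\end{rem}

\end{document}
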